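\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Pch}{\mathcal{P}^{ch}}
\newcommand{\Pcl}{\mathcal{P}^{cl}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\HH}{H}

\title{Quantization of Poisson Pseudoalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

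\begin{document}

\begin{abstract}
Let $H$ be the universal enveloping algebra of a unimodular Lie algebra of dimension $N$. For every $n\ge0$, we construct a differential graded operad $\Pch_{H,n}(V)$, which describes operator products in $N$ holomorphic and $n$ topological directions. It reduces to the chiral operad for $(n,N)=(0,1)$, and to the operad of chains on little $n$-cubes for $N=0$, $V=\CC$. When $n+N\ge2$, its cohomology is a graded version of the operad $\Pcl_H(V)$ of \cite{BW23}, which governs Poisson pseudoalgebras. Our main theorem is that $\Pch_{H,n}(V)$ is formal for all $N$ and all $n\ge2$. This extends the Kontsevich--Tamarkin formality theorem to the holomorphic-topological setting, and it implies that in this range every shifted Poisson pseudoalgebra can be quantized. When quasiconstant coefficients are allowed, formality holds if and only if $n\ge2$.
\end{abstract}

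\maketitle
\tableofcontents

\section{Introduction}

A vertex algebra can be viewed as a Lie algebra for a suitable notion of multilinear maps \cite{BD04,BDHK19}. Recall that the \emph{chiral operad} $\Pch(V)$ of a $\CC[\partial]$-module $V$ consists, in arity $r$, of the maps
\begin{equation*}
\CC\bigl[(z_i-z_j)^{\pm1}\bigr]_{i<j}\otimes V^{\otimes r}\to
V[\lambda_1,\dots,\lambda_r]/\langle\partial+\lambda_1+\dots+\lambda_r\rangle
\end{equation*}
satisfying two sesquilinearity conditions. It is filtered by the number of divisors on which poles occur. For a free module $V$, the associated graded is the \emph{classical operad} $\Pcl(V)$, which governs Poisson vertex algebras \cite{BD04,BDHK20}. The problem of going back from the classical structure to the chiral one was posed by Beilinson and Drinfeld, and was related to formality by Tamarkin \cite{Ta02}; see \cite{KZ25,BN26} for recent work.

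On the classical side, one can replace $\CC[\partial]$ with a cocommutative Hopf algebra $H$. This leads to the Lie pseudoalgebras of \cite{BDK01}, and to the \emph{generalized classical operad} $\Pcl_H$ and the \emph{Poisson pseudoalgebras} of Bakalov and Wang \cite{BW23}. The main case is $H=U(\dd)$, where $\dd$ is a Lie algebra of finite dimension $N$. It is natural to ask of what structure a Poisson pseudoalgebra is the classical limit, and whether it can always be quantized.

For $N\ge2$, a function has no poles along a diagonal, so the chiral side has to be derived. Derived chiral algebras were introduced in \cite{FG12}, and explicit models on affine space were given in \cite{FGY25,GWW25}. Quantum field theory suggests adding $n$ topological directions to the $N$ holomorphic ones. The local operators of a holomorphic-topological theory on $\RR^n\times\CC^N$ carry, in cohomology, a commutative product and a $\lambda$-bracket of degree $1-n-N$; see \cite{OY20,CDG23,GKW24}, and \cite{GW23,AKY24} for the case $n=N=1$.

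In this paper, we construct a \emph{generalized chiral operad} $\Pch_{H,n}(V)$ for every $n\ge0$. An operation in it is a family of configurations of little $n$-cubes, which are allowed to meet, together with a pseudo-operation having poles for those pairs of cubes that do meet. We show that its cohomology is $\Pcl_H(V)$ with each edge of a graph placed in degree $1-n-N$ (Theorem \ref{tcoh}). We denote this graded operad by $\Pcl_{H,n+N}(V)$. Our main result, Theorem \ref{tformal}, is the following \emph{formality theorem}: there is a chain of quasi-isomorphisms of operads
\begin{equation}\label{main}
\Pch_{H,n}(V)\simeq\Pcl_{H,n+N}(V)\qquad\text{for all }\; N\ge0,\;\; n\ge2 .
\end{equation}
Thus, for $n\ge2$, quantum structures on $V$ are classified by homotopy Poisson pseudoalgebra structures. Every shifted Poisson pseudoalgebra has a quantization, with no assumption of finiteness or smoothness (Theorem \ref{tquant}). The equivalence \eqref{main} also holds over any algebra of quasiconstants, and in this form it is false for $n=0$ and $n=1$ (Theorem \ref{tsharp}).

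For $N=0$, Eq.\ \eqref{main} is the formality of the little cubes operad \cite{Ta03,Ko99,LV14}. For $N\ge1$, the closest earlier results are the non-renormalization theorems of \cite{GKW24,BG24,WW24}. They assert that the Feynman loop integrals responsible for anomalies vanish when $n\ge2$, and they concern perturbations of free fields. To our knowledge, formality at the level of operads, which applies to all algebras at once, was not known for any $N\ge1$.

Our proof does not use Feynman integrals. We separate two of the topological directions, and replace the corresponding configuration spaces by their homology. This produces an additional grading, with respect to which the cohomology of the whole operad turns out to be pure. The deduction of formality from purity is well known \cite{Pe14,CH20}, and the idea of taking the grading from a two-dimensional factor was used for little disks in \cite{BH21}. In dimension two, we need the formality of configuration spaces indexed by graphs. We prove it by the method of logarithmic forms of Vaintrob \cite{Va21} and Dupont--Panzer--Pym \cite{DPP24}; a closely related statement appears in \cite{KL25}.

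The plan of the paper is the following. Sect.\ \ref{sec2} fixes the notation and recalls the generalized classical operad. In Sect.\ \ref{sec3}, we define $\Pch_{H,n}$ and compute its cohomology. The formality theorem is proved in Sect.\ \ref{sec4}. In Sect.\ \ref{sec5}, we apply it to quantization and discuss the cases $n=0,1$.

\section{Preliminaries}\label{sec2}

In this section, we set up the language in which the classical and chiral operads can be compared.

\subsection{Conventions}\label{sconv}
We work over $\CC$, with cohomological gradings, and omit the signs prescribed by the Koszul--Quillen rule. Throughout, $H=U(\dd)$, where $\dd$ is a Lie algebra of dimension $N\ge0$ with a fixed basis. We assume that $\dd$ is \emph{unimodular}, i.e., $\mathrm{tr}\,\mathrm{ad}=0$. As in \cite{BW23}, we write $h_{(1)}\otimes h_{(2)}$ for the coproduct of $h$, and a negative index indicates the antipode.

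Operads are indexed by nonempty finite sets $I$. For $\emptyset\ne S\subset I$, let $I/S$ be obtained by clasping $S$ into one element $*$. The compositions are written as
\begin{equation*}
\mathcal{P}(I/S)\otimes\mathcal{P}(S)\to\mathcal{P}(I),\qquad Y\otimes X\mapsto Y\circ X .
\end{equation*}

A \emph{graph} on $I$ is a set of two-element subsets of $I$. We denote by $\pi(\Gamma)$ the partition of $I$ into the connected components of a graph $\Gamma$, and let $k(\Gamma)=|I|-|\pi(\Gamma)|$. Thus $|\Gamma|\ge k(\Gamma)$, with equality exactly for forests. If $G$ is a graph on $I/S$ and $G'$ is a graph on $S$, their \emph{substitution} $G\circ G'$ is the graph on $I$ formed by the edges of $G'$ and all pairs $e\not\subset S$ whose image $\bar e\subset I/S$ belongs to $G$. Substitution is associative, and commutes with intersections and complements.

We fix a bounded complex $V$ of graded projective $H$-modules; for instance, a single graded projective module. Spaces of maps are direct sums of their homogeneous components. Our operads will have two gradings and two differentials. One pair is induced from $V$, and the other comes from the coefficients. \emph{Unless the word ``total'' is used, degrees, cohomology and quasi-isomorphisms refer to the second pair.} Since the complex $V$ is bounded, every quasi-isomorphism in this sense is also a total quasi-isomorphism.

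\subsection{Functions of relative positions}
We let
\begin{equation*}
H^I:=H^{\otimes I},\qquad V_I:=H^I\otimes_HV,\qquad R_I:=(H^I\otimes_H\CC)^* .
\end{equation*}
The algebra $R_I$ consists of the functions of points $g_i$ ($i\in I$) of the formal group of $\dd$ that are invariant under $(g_i)\mapsto(g_ig)$. It is a ring of power series in $N(|I|-1)$ variables. We have the actions
\begin{equation*}
(hf)(g)=f(h_{(-1)}g),\qquad f\cdot(g\otimes_Hv)=f(g_{(1)})\,g_{(2)}\otimes_Hv
\qquad(f\in R_I,\; g,h\in H^I).
\end{equation*}
They make $V_I$ a module over the smash product $D_I:=R_I\,\#\,H^I$. For a $D_I$-module $M$, the space of \emph{operations with coefficients in} $M$ is
\begin{equation*}
\Op(M):=\Hom_{D_I}(M\otimes V^{\otimes I},V_I),
\end{equation*}
where $H^I$ acts diagonally on the source and $R_I$ acts on $M$.

For a partition $\pi$ of $I$, the iterated coproducts give embeddings $H^\pi\subset H^I$ and $V_\pi\subset V_I$. Dually, we get the restriction $R_I\to R_\pi$ to a diagonal, whose kernel is denoted $\mathfrak{a}_\pi$. For an oriented edge $e=(i,j)$, let $u_e^1,\dots,u_e^N\in R_I$ be the coordinates of $u_e=\log(g_ig_j^{-1})$. If $\Gamma$ is a forest with $k$ edges and $\pi(\Gamma)=\pi$, then the $u_e^a$ ($e\in\Gamma$) generate $\mathfrak{a}_\pi$ and are part of a regular system of parameters. Hence $R_I$ has only one nonzero local cohomology module with support in $\mathfrak{a}_\pi$, namely
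\begin{equation*}
L_\pi:=\HH^{Nk}_{\mathfrak{a}_\pi}(R_I).
\end{equation*}
When the edges of $\Gamma$ are oriented and ordered, $L_\pi$ contains the \emph{delta-function} $\delta_\Gamma=\prod_{e\in\Gamma}\delta_e$, where $\delta_e$ is the \v{C}ech class of $1/(u_e^1\cdots u_e^N)$.

The vectors $\varepsilon_i-\varepsilon_j\in\mathbb{Z}^I$, for $(i,j)\in\Gamma$, form a basis of a lattice that depends only on $\pi$. For two such forests, we denote by $\det(\Gamma,\Gamma')=\pm1$ the determinant of the change of basis.

\begin{lemma}\label{lop}
{\rm(a)} The functor $\Op$ is exact.

{\rm(b)} The element $\delta_\Gamma$ is $H^\pi$-invariant, and evaluation at $\delta_\Gamma$ gives an isomorphism
$\Op(L_\pi)\cong\Hom_{H^\pi}(V^{\otimes I},V_\pi)$.

{\rm(c)} We have $\delta_{\Gamma'}=\det(\Gamma,\Gamma')^N\delta_\Gamma$.
\end{lemma}
\begin{proof}
(a) We may replace the copies of $V$ in the source with a free module $H\otimes U$. Then the functor becomes $\Hom_{R_I}(M\otimes U^{\otimes I},V_I)$. For $j\in I$, the $R_I$-module $V_I\cong H^{I\setminus j}\otimes V$ is a direct sum of copies of the injective hull of the residue field. It is injective, because $R_I$ is Noetherian.

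(b) The copy of $\dd$ attached to a block of $\pi$ acts on $u_e$ by the adjoint action if $e$ lies in that block, and trivially otherwise. Hence every $\delta_e$ is invariant, by unimodularity. The annihilator of $\mathfrak{a}_\pi$ in $L_\pi$ is the free module $R_\pi\delta_\Gamma$. Since $\dd^I/\dd^\pi$ trivializes the normal bundle of the diagonal, Kashiwara's lemma shows that $L_\pi=H^I\otimes_{H^\pi}R_\pi\delta_\Gamma$, and that the annihilator of $\mathfrak{a}_\pi$ in $V_I=H^I\otimes_{H^\pi}V_\pi$ is $V_\pi$. Thus $L_\pi\otimes V^{\otimes I}$ is induced from $R_\pi\delta_\Gamma\otimes V^{\otimes I}$, and (b) follows from Frobenius reciprocity.

(c) For $i,j,l$ in the same block, $u_{ji}=-u_{ij}$ and $u_{il}\equiv u_{ij}+u_{jl}$ modulo $\mathfrak{a}_\pi^2$. Now use the transformation law for \v{C}ech classes.
\end{proof}

\subsection{The graded classical operad}\label{scl}
Fix $m\ge1$. An element $Y\in\Pcl_{H,m}(V)(I)$ assigns a map
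\begin{equation*}
Y^\Gamma\in\Hom_{H^{\pi(\Gamma)}}(V^{\otimes I},V_{\pi(\Gamma)})
\end{equation*}
to every forest $\Gamma$ on $I$ with oriented and ordered edges, so that the following two conditions hold.

\begin{itemize}
\item \textbf{Sign rule:} reversing an edge multiplies $Y^\Gamma$ by $(-1)^m$, and transposing two edges multiplies it by $(-1)^{m-1}$.
\item \textbf{Cycle condition:} if a graph $\Gamma$ has edges $e_0,\dots,e_k$, and its only cycle is the oriented cycle $e_0,\dots,e_l$, then
\begin{equation}\label{cycle}
\sum_{i=0}^l(-1)^{i(m-1)}\,Y^{\Gamma\setminus e_i}=0 .
\end{equation}
\end{itemize}

The part supported on forests with $k$ edges is placed in degree $-k(m-1)$. To define the composition, let $\Gamma|_S$ consist of the edges of $\Gamma$ inside $S$, and let $\Gamma/S$ consist of the images of the other edges. We set $(Y\circ X)^\Gamma=0$ if $\Gamma/S$ has a multiple edge or a cycle. Otherwise, the components $S_1,\dots,S_s$ of $\Gamma|_S$ lie in distinct components $S_l\sqcup E_l$ of $\Gamma$. Write $f^{B}$ for the action of $f\in H$ on the factors labeled by $B$ via the iterated coproduct. If $X^{\Gamma|_S}(v)=\sum(f_1\otimes\dots\otimes f_s)\otimes_Hx$, then
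\begin{equation}\label{clcomp}
(Y\circ X)^\Gamma(v\otimes w):=\sum\Bigl(\prod_{l}f_{l(1)}^{S_l\sqcup E_l}\Bigr)\,
Y^{\Gamma/S}\Bigl(x\otimes\Bigl(\prod_lf_{l(-2)}^{E_l}\Bigr)w\Bigr),
\end{equation}
where $v\in V^{\otimes S}$ and $w\in V^{\otimes(I\setminus S)}$.

For odd $m$, this is the operad $\Pcl_H(V)$ of \cite[Sect.\ 3.2]{BW23} without its arity zero part, graded by a multiple of the number of edges. For even $m$, it is the version in which the edges are odd.

\section{Generalized Chiral Operad $\Pch_{H,n}$}\label{sec3}

In this section, we construct the operad $\Pch_{H,n}(V)$ and identify its classical limit.

\subsection{Operations with poles along a graph}
Let $e$ be a two-element set. The punctured spectrum of $R_e$ is covered by the open sets $\{u_e^a\ne0\}$. The Thom--Sullivan totalization of the \v{C}ech complex of this cover is a commutative differential graded (dg) $R_e$-algebra, with compatible actions of $H^e$ and $S_2$. We choose an equivariant semifree resolution of it,
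\begin{equation*}
J_e=R_e\otimes\mathrm{Sym}(E),
\end{equation*}
by the usual process of adjoining generators, each time a free module over $H^e\rtimes S_2$. The same choice is used for all $e$.

The complex $\bar J_e:=J_e/R_e$ is semifree over $R_e$, and $\bar J_e[-1]$ computes the local cohomology of $R_e$ at the maximal ideal. As a graded $D_e$-module, we identify $\bar J_e$ with the ideal of $J_e$ generated by $E$.

For a graph $G$ on $I$, we define
\begin{equation*}
J_G:=\bigotimes_{e\in G}(R_I\otimes_{R_e}J_e),\qquad P_G:=\Op(J_G),
\end{equation*}
where the big tensor product is over $R_I$. The complex $\bar J_G$ is defined in the same way from the $\bar J_e$. An inclusion $G_1\subset G_2$ gives a \emph{restriction map} $P_{G_2}\to P_{G_1}$.

Now let $G$ and $G'$ be graphs on $I/S$ and $S$. Then $J_{G\circ G'}=J_\out\otimes_{R_S}J_{G'}$, where $J_\out$ corresponds to the edges that are not contained in $S$. The restriction $R_I\to R_{I/S}$ and the isomorphisms $J_e\cong J_{\bar e}$ define an $H^{I/S}$-equivariant homomorphism of dg algebras
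\begin{equation*}
\mu_S\colon J_\out\to J_G .
\end{equation*}
For $Y\in P_G$, $X\in P_{G'}$, $a\in J_\out$ and $b\in J_{G'}$, write $X(b\otimes v)=\sum g\otimes_Hx$ with $g\in H^S$, and let
\begin{equation}\label{chcomp}
(Y\circ X)(ab\otimes v\otimes w):=\sum g_{(1)}\,Y\bigl(\mu_S(g_{(-2)}a)\otimes x\otimes w\bigr)\in V_I .
\end{equation}

\begin{proposition}\label{pcomp}
Eq.\ \eqref{chcomp} defines chain maps $P_G\otimes P_{G'}\to P_{G\circ G'}$. They are associative, unital and equivariant, and they commute with the restriction maps.
\end{proposition}
\begin{proof}
For a $D_{I/S}$-module $M$, the space $\iota_*M:=H^I\otimes_{H^{I/S}}M$ is a $D_I$-module, with $f\cdot(g\otimes y)=g_{(1)}\otimes\mu_S(g_{(-2)}f)y$ for $f\in R_I$. We have $\iota_*V_{I/S}=V_I$. Consider the map
\begin{align*}
\Phi\colon J_\out\otimes_{R_S}V_S\otimes V^{\otimes(I\setminus S)}&\to\iota_*\bigl(J_G\otimes V^{\otimes(I/S)}\bigr),\\
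a\otimes(g\otimes_Hx)\otimes w&\mapsto g_{(1)}\otimes\bigl(\mu_S(g_{(-2)}a)\otimes x\otimes w\bigr).
\end{align*}
It respects $\otimes_H$, because $\mu_S$ is equivariant. It respects $\otimes_{R_S}$, because $\mu_S(g_{(-1)}f)$ is the scalar $f(g)$ for $f\in R_S$. It is $R_I$-linear since $\mu_S$ is multiplicative, and $H^I$-linear by the antipode axiom. Therefore $Y\circ X=\iota_*(Y)\,\Phi\,(1\otimes X\otimes1)$ is a well-defined homomorphism of $D_I$-modules. As $\Phi$ is a chain map, so is the composition.

To check associativity, let $S\subset T\subset I$, and let $X,Y,Z$ be operations on $S$, $T/S$, $I/T$. Write the coefficient as $a_3a_2a_1$, where $a_1$ involves the edges in $S$, $a_2$ the other edges in $T$, and $a_3$ the rest. Put
\begin{equation*}
X(a_1\otimes v)=\sum g\otimes_Hx,\qquad
Y\bigl(\mu_S(g_{(-2)}a_2)\otimes x\otimes w\bigr)=\sum g'\otimes_Hy .
\end{equation*}
The map $\mu_S$ commutes with $g'\in H^{T/S}$, and $\mu_{T/S}\,\mu_S=\mu_T$. Hence both $Z\circ(Y\circ X)$ and $(Z\circ Y)\circ X$ take the value
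\begin{equation*}
\sum g_{(1)}g'_{(1)}\,Z\bigl(\mu_T(g'_{(-2)}g_{(-3)}a_3)\otimes y\otimes w'\bigr)
\end{equation*}
on $a_3a_2a_1\otimes v\otimes w\otimes w'$. Insertions in disjoint subsets $S$ and $S'$ commute, because $H^S$ and $\mu_S$ commute with $H^{S'}$ and $\mu_{S'}$. The remaining claims are immediate from \eqref{chcomp}.
\end{proof}

\subsection{Definition of $\Pch_{H,n}$}
Let $\mathcal{C}_n$ be the monoid of little $n$-cubes, that is, of maps from $[-1,1]^n$ to itself that are affine and strictly increasing in each coordinate separately. The spaces $\mathcal{C}_n^I$ form an operad, in which no disjointness is required. For $|I|=1$, we keep only the identity cube. For a pair $e\subset I$, let $U_e\subset\mathcal{C}_n^I$ be the open set on which the two closed cubes labeled by $e$ are disjoint. To a singular simplex $\sigma$ of $\mathcal{C}_n^I$, we attach the graph
\begin{equation*}
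G(\sigma):=\{\,e\mid\sigma\text{ is not contained in }U_e\,\}.
\end{equation*}
The graph of a face of $\sigma$ is contained in $G(\sigma)$, and $G(\sigma\circ\sigma')\subset G(\sigma)\circ G(\sigma')$. Due to Proposition \ref{pcomp}, the complexes $\bigoplus_{\dim\sigma=p}P_{G(\sigma)}$ therefore form a simplicial dg operad.

\begin{definition}
The \emph{generalized chiral operad} $\Pch_{H,n}(V)$ is the normalization of this simplicial dg operad:
\begin{equation*}
\Pch_{H,n}(V)(I)=\bigoplus_{\sigma\text{ nondegenerate}}P_{G(\sigma)}[\dim\sigma],
\end{equation*}
with compositions defined by means of the Eilenberg--Zilber shuffle map.
\end{definition}

The definition expresses the fact that two points of $\RR^n\times\CC^N$ are distinct when they are separated in at least one of the two factors.

\begin{example}\label{exs}
(a) For $n=0$, every $G(\sigma)$ is the complete graph, so the coefficients are the derived functions on the complement of all diagonals. If moreover $N=1$, the quasi-isomorphism $J_e\to R_e[u_e^{-1}]$ shows that $\Pch_{H,0}(V)$ is quasi-isomorphic to the chiral operad $\Pch(V)$.

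(b) For $N=0$, the complex $P_G$ is acyclic unless $G=\emptyset$. Hence $\Pch_{\CC,n}(V)$ is quasi-isomorphic to the tensor product of the endomorphism operad of $V$ and the chain operad of disjoint little $n$-cubes.

(c) For $n=N=1$, the binary operations have coefficients in the derived functions on two formal disks glued along the punctured disk. This is the formal raviolo of \cite{GW23}.
\end{example}

\subsection{Cohomology of $\Pch_{H,n}$}\label{scoh}

\begin{theorem}\label{tcoh}
Let $m=n+N\ge1$. The cohomology operad of $\Pch_{H,n}(V)$ has a filtration whose associated graded is $\Pcl_{H,m}(V)$. For $m\ge2$, the cohomology operad itself is isomorphic to $\Pcl_{H,m}(V)$.
\end{theorem}

We will obtain the theorem from a spectral sequence, which is analyzed in the next three lemmas. The splittings $J_e=R_e\oplus\bar J_e$ give $P_G=\bigoplus_{\Gamma\subset G}\Op(\bar J_\Gamma)$, and the restriction maps are the projections. Hence, as graded spaces,
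\begin{equation}\label{decomp}
\Pch_{H,n}(V)(I)=\bigoplus_\Gamma\Op(\bar J_\Gamma)\otimes T^n_\Gamma,\qquad
T^n_\Gamma:=C_\bullet(\mathcal{C}_n^I)\Big/\sum_{e\in\Gamma}C_\bullet(U_e),
\end{equation}
where $\Gamma$ runs over all graphs on $I$, and $C_\bullet$ denotes normalized singular chains. The differential is the sum of the differentials of the summands and of maps that add one edge $e$. The latter are induced by the component $\bar J_e\to R_e$ of the differential of $J_e$ and by the projection $T^n_{\Gamma\setminus e}\to T^n_\Gamma$.

Let $F^p$ be the sum of the terms with $|\Gamma|\ge p$. By \eqref{chcomp}, the $\Gamma$-component of $Y\circ X$ depends only on the $\Gamma|_S$-component of $X$ and on the component of $Y$ at the graph obtained from $\Gamma/S$ by merging multiple edges. Hence $F^p\circ F^q\subset F^{p+q}$, and we get a spectral sequence of operads. It converges, since the filtration is finite in each arity.

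Let $\Delta_\pi\subset(\RR^n)^I$ be the diagonal given by a partition $\pi$. For $k=|I|-|\pi|$, consider the line
\begin{equation*}
O_\pi:=\HH^{nk}\bigl((\RR^n)^I,(\RR^n)^I\setminus\Delta_\pi\bigr).
\end{equation*}
For every forest $\Gamma$ with $\pi(\Gamma)=\pi$, it is spanned by the product $\tau_\Gamma$ of the Thom classes $\tau_e$ of the edges, and $\tau_{\Gamma'}=\det(\Gamma,\Gamma')^n\tau_\Gamma$. We denote by $\det\Gamma$ the top exterior power of the vector space with basis $\Gamma$.

\begin{lemma}\label{le1}
Let $\Gamma$ be any graph, $\pi=\pi(\Gamma)$ and $k=k(\Gamma)$. Then the cohomology of $\bar J_\Gamma$ is $\det\Gamma\otimes L_\pi$, in degree $Nk-|\Gamma|$, and the cohomology of $T^n_\Gamma$ is $O_\pi^*$, in degree $-nk$. If $e$ lies on a cycle of $\Gamma$, the maps relating $\Gamma$ and $\Gamma\setminus e$ induce the identity on $L_\pi$ and $O_\pi^*$, and the contraction with $e$ on $\det\Gamma$.
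\end{lemma}
\begin{proof}
The maps $R_e\to R_I$ are flat. The tensor product of the local cohomology complexes of several ideals is the local cohomology complex of their sum, compatibly with the canonical maps to $R_I$. In our case the sum is $\mathfrak{a}_\pi$, and this proves the claims about $\bar J_\Gamma$.

By excision, $T^n_\Gamma$ computes the homology of the pair $(\mathcal{C}_n^I,\bigcup_{e\in\Gamma}U_e)$. Shrinking the cubes, we see that taking their centers maps this pair to $((\RR^n)^I,(\RR^n)^I\setminus\Delta_\pi)$ by homotopy equivalences. This proves the claims about $T^n_\Gamma$.
\end{proof}

For a forest $\Gamma$, we regard $\delta_e$ as a cohomology class of $\bar J_e$ of degree $N-1$, and put $\omega_\Gamma:=\prod_{e\in\Gamma}(\delta_e\tau_e)$. For an element $Y$ of the page $E_1$, let $Y^\Gamma$ be the value of its $\Gamma$-component at $\omega_\Gamma$.

\begin{lemma}\label{le2}
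The page $E_2$ is a subspace of the sum of the forest terms of $E_1$. The map $Y\mapsto(Y^\Gamma)$ identifies it with $\Pcl_{H,m}(V)(I)$ as a graded space.
\end{lemma}
\begin{proof}
By Lemmas \ref{lop}(a) and \ref{le1}, the term of $E_1$ labeled by $\Gamma$ has degree $|\Gamma|-mk(\Gamma)$. Since $m\ge1$, the differential $d_1$ cannot change $k(\Gamma)$. Therefore
\begin{equation*}
(E_1,d_1)=\bigoplus_\pi\Hom\bigl(A_\pi\otimes O_\pi,\Op(L_\pi)\bigr),\qquad
A_\pi:=\bigoplus_{\pi(\Gamma)=\pi}\det\Gamma,
\end{equation*}
where the differential of $A_\pi$ deletes an edge lying on a cycle. This is the complex of the sets of atoms with join $\pi$ in the partition lattice. As this lattice is geometric, Folkman's theorem \cite{Fo66} says that the homology of $A_\pi$ is concentrated in the lowest degree, which is spanned by forests. Thus $E_2$ consists of the elements supported on forests that vanish on the boundaries of the graphs with one cycle.

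Let $\Gamma$ be as in \eqref{cycle}. The vectors in $\mathbb{Z}^I$ attached to $e_0,\dots,e_l$ sum to zero, so $\det(\Gamma\setminus e_0,\Gamma\setminus e_i)=(-1)^i$. By Lemma \ref{lop}(c), the boundary of $(e_0\wedge\dots\wedge e_k)\otimes\delta_{\Gamma\setminus e_0}\tau_{\Gamma\setminus e_0}$ is, up to an overall sign, $\sum_{i=0}^l(-1)^{i+im}\omega_{\Gamma\setminus e_i}$. This gives the cycle condition. The sign rule holds because $\delta_e\tau_e$ has degree $m-1$, and is multiplied by $(-1)^{N+n}$ when $e$ is reversed. It remains to apply Lemma \ref{lop}(b).
\end{proof}

\begin{lemma}\label{le3}
Under the identification of Lemma \ref{le2}, the composition in $E_2$ is given by \eqref{clcomp}.
\end{lemma}
\begin{proof}
Let $X,Y\in E_2$, and let $\Gamma$ be a forest. If $\Gamma/S$ has a multiple edge, then the $\Gamma$-component of the composition has higher filtration, so it does not contribute. If $\Gamma/S$ has a cycle but no multiple edges, then the relevant component of $Y$ is zero in $E_1$. In both cases $(Y\circ X)^\Gamma=0$.

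Suppose that $\Gamma/S$ is a forest. The composition of cubes pulls $\tau_e$ back to $\tau_e$ for $e\subset S$, and to $\tau_{\bar e}$ otherwise, as one sees from a linear homotopy between the differences of centers. Next, write $\delta_\Gamma=\delta_\out\,\delta_{\Gamma|_S}$ and apply \eqref{chcomp}, in which now $g=\prod_lf_l^{S_l}$. Every edge of $\Gamma$ is either contained in $S_l\sqcup E_l$ or disjoint from it. Hence $\delta_\out$ is invariant under the diagonal action of $H$ on $S_l\sqcup E_l$, which means that
\begin{equation*}
f_{(-1)}^{S_l}\,\delta_\out=f^{E_l}\,\delta_\out,\qquad f\in H .
\end{equation*}
The map $\mu_S$ commutes with $f^{E_l}$, and sends $\delta_\out$ to $\delta_{\Gamma/S}$. Finally, the $H^{I/S}$-linearity of $Y$ gives
\begin{equation*}
Y\bigl(f^{E_l}\delta_{\Gamma/S}\otimes x\otimes w\bigr)
=f_{(1)}^{E_l}\,Y\bigl(\delta_{\Gamma/S}\otimes x\otimes f_{(-2)}^{E_l}w\bigr).
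\end{equation*}
Substituting these identities in \eqref{chcomp} for $l=1,\dots,s$, we obtain \eqref{clcomp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tcoh}]
The part of $E_2$ of filtration $k$ has degree $-k(m-1)$. The higher differentials increase both the filtration and the degree, so they vanish. This proves the first claim. For $m\ge2$, the filtration has only one jump in each degree of the cohomology, so the cohomology operad coincides with its associated graded.
\end{proof}

\section{Formality of $\Pch_{H,n}$}\label{sec4}

This section is devoted to our main theorem.

\begin{theorem}\label{tformal}
Let $H=U(\dd)$, where $\dd$ is a unimodular Lie algebra of dimension $N$, and let $V$ be a bounded complex of graded projective $H$-modules. For every $n\ge2$, the operads $\Pch_{H,n}(V)$ and $\Pcl_{H,n+N}(V)$ are connected by a chain of quasi-isomorphisms of dg operads, which induces the isomorphism of Theorem \ref{tcoh}.
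\end{theorem}

We first establish a statement about configurations in the plane, which involves neither $H$ nor $V$.

\subsection{Graph operads}
A \emph{graph operad} $Q$ assigns an object $Q_G$ to every graph $G$, functorially in bijections of the vertex sets, with the unit object assigned to the one-vertex graph. It is equipped with functorial maps $Q_{G_1}\to Q_{G_2}$ for $G_1\subset G_2$, and with associative compositions $Q_G\otimes Q_{G'}\to Q_{G\circ G'}$ compatible with these maps. Thus graph operads are algebras over a colored operad, whose colors are the graphs with at least two vertices.

In this subsection, $A$ denotes the complement of $G$. Our main example is the topological graph operad
\begin{equation*}
\mathcal{U}_G:=\bigcap_{e\in A}U_e\subset\mathcal{C}_2^I .
\end{equation*}
Taking centers gives a homotopy equivalence from $\mathcal{U}_G$ to
\begin{equation*}
\Conf_A:=\{\,c\in\CC^I\mid c_i\ne c_j\text{ for all }\{i,j\}\in A\,\}.
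\end{equation*}

\begin{proposition}\label{pplane}
The dg graph operads $C_\bullet(\mathcal{U})$ and $\HH_\bullet(\mathcal{U})$ are connected by a chain of quasi-isomorphisms.
\end{proposition}

For the proof, we compactify $\Conf_A$. A \emph{tube} is a subset $B\subset I$ with $|B|\ge2$ on which $A$ induces a connected graph. Let $F_A$ be the closure of the image of $\Conf_A$ in the product, over all tubes, of the spheres $((\CC^B/\CC)\setminus0)/\RR_{>0}$.

The tubes form a building set in the sense of \cite{DP95}, and $F_A$ is the product of the real models \cite{Ga03} for the connected components of $A$. We use the following standard description of it. The space $F_A$ is a compact submanifold with corners, and its interior is the quotient of $\Conf_A$ by the translations and positive dilations of each connected component. Every point of $F_A$ determines a family $\mathcal{N}$ of pairwise nested or disjoint tubes, containing the maximal ones, such that near this point
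\begin{equation}\label{chart}
c_i-c_j=\varphi_{ij}\prod_{B\in\mathcal{N},\;B\supset\{i,j\}}\rho_B,\qquad\{i,j\}\in A .
\end{equation}
Here the $\varphi_{ij}$ are smooth nonvanishing functions on $F_A$. For a maximal tube $B$, the function $\rho_B$ on $\Conf_A$ is the size of the component $B$. The other $\rho_B$ are the boundary coordinates of $F_A$.

The spaces $F_A$ form a graph operad. Indeed, a tube $B$ of $A\circ A'$ is either a tube of $A'$, or it projects onto a tube $\bar B$ of $A$. In the first case, the $B$-component of $x\circ x'$ is $x'_B$. In the second case, it is the pullback of $x_{\bar B}$ under $B\to\bar B$.

\begin{lemma}\label{lfm}
The graph operads $\mathcal{U}$ and $F$ are connected by a chain of morphisms that are homotopy equivalences for each graph.
\end{lemma}
\begin{proof}
Let $\mathcal{U}'\subset\mathcal{U}$ consist of the configurations of squares. A square is given by its center $c_i$ and its radius $r_i$ in the maximum norm $|\cdot|$. The inclusion is a homotopy equivalence, since both spaces are equivalent to $\Conf_A$. Map $\mathcal{U}'_G$ to
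\begin{equation*}
(\CC\times\RR)^I\times\prod_{\text{tubes }B}\bigl((\CC^B/\CC\oplus\RR^B)\setminus0\bigr)/\RR_{>0} .
\end{equation*}
Let $\widehat F_A$ be the part of the closure of the image on which the $e$-component satisfies $r_i+r_j<|c_i-c_j|$, for every $e=\{i,j\}\in A$. At a point of $\widehat F_A$, there are numbers $\theta_e<1$ such that $r_i+r_j=\theta_e|c_i-c_j|$ in every $B$-component with $B\supset e$. As $B$ is connected, the centers in a $B$-component are never all equal.

The composition of squares is given by $c_i=c_*+r_*c_i'$ and $r_i=r_*r_i'$ for $i\in S$. These formulas are linear in the data of the outer configuration. For an edge $\{*,j\}$ of $A$, they give
\begin{equation*}
|c_i-c_j|-r_i-r_j\ge|c_*-c_j|-r_*-r_j=(1-\theta_{\{*,j\}})\,|c_*-c_j| .
\end{equation*}
Hence they send a $\bar B$-component to a nonzero $B$-component, and they preserve the strict inequalities. So the composition extends continuously to $\widehat F$, which becomes a graph operad.

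We embed $F$ in $\widehat F$ by setting all radii and the component in $(\CC\times\RR)^I$ equal to zero. This is a morphism of graph operads. Rescaling first the radii and then that component gives a deformation retraction of $\widehat F_A$ onto $F_A$. The composite $\mathcal{U}'_G\to\widehat F_A\to F_A$ is given by the centers, so it is a homotopy equivalence. Thus $\mathcal{U}\leftarrow\mathcal{U}'\to\widehat F\leftarrow F$ is the required chain.
\end{proof}

For $e=\{i,j\}\in A$, let $\ell_e$ be the real part of $\log(c_i-c_j)$. We consider three dg algebras of complex-valued forms on $\Conf_A$:
\begin{itemize}
\item $\Omega_A$ consists of the pullbacks of smooth forms on $F_A$;
\item $\Omega^{\log}_A$ is generated by $\Omega_A$ and all $\ell_e$, $d\ell_e$;
\item $\Lambda_A$ is generated by the forms $d\log(c_i-c_j)$, $\{i,j\}\in A$.
\end{itemize}
Note that $\Lambda_A\subset\Omega_A^{\log}$, because $d\arg(c_i-c_j)\in\Omega_A$.

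\begin{lemma}\label{llog}
The inclusions $\Omega_A\to\Omega_A^{\log}\leftarrow\Lambda_A$ are quasi-isomorphisms.
\end{lemma}
\begin{proof}
By partitions of unity, $\Omega^{\log}_A$ is the complex of global sections of a complex of fine sheaves on $F_A$. Every $B\in\mathcal{N}$ is the smallest member of $\mathcal{N}$ containing some edge. Hence, by \eqref{chart}, these sheaves are locally generated by the smooth forms and by $\log\rho_B$, $d\log\rho_B$ for $B\in\mathcal{N}$.

They satisfy the Poincar\'e lemma. Indeed, fix $\rho=\rho_B$. Define the \emph{regularized value} at $\rho=0$ of a coefficient $\sum_jf_j\log^j\rho$ to be $f_0|_{\rho=0}$; it is determined by the asymptotics as $\rho\to0$. A coefficient $f\log^j\rho$ is the image under $\rho\,\partial_\rho$ of a unique coefficient with zero regularized value, namely
\begin{equation*}
f(0)\,\frac{\log^{j+1}\rho}{j+1}+\int_0^1\frac{f(t\rho)-f(0)}{t}\,(\log\rho+\log t)^j\,dt .
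\end{equation*}
This gives a homotopy between the identity and the regularized restriction to $\rho=0$. After applying it to all $\rho_B$, we are left with smooth forms on a ball.

Therefore the first inclusion is a quasi-isomorphism, and $\Omega_A^{\log}$ computes the cohomology of $\Conf_A$. By Brieskorn's theorem on hyperplane arrangements \cite{Br73}, $\Lambda_A$ maps isomorphically onto this cohomology.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pplane}]
For $c\in\Conf_A$ and $c'\in\Conf_{A'}$, let $\gamma_\epsilon(c,c')$ be the configuration with points $c_j$ ($j\notin S$) and $c_*+\epsilon c_i'$ ($i\in S$). It lies in $\Conf_{A\circ A'}$ for small $\epsilon>0$. Its image in $F_{A\circ A'}$ extends smoothly to $\epsilon=0$, where it equals the composition in $F$. Moreover, $\gamma_\epsilon^*\ell_e=\log\epsilon+\ell_e$ for $e\subset S$, and $\gamma_\epsilon^*\ell_e=\ell_{\bar e}+O(\epsilon)$ otherwise. Thus, for every $\alpha\in\Omega^{\log}_{A\circ A'}$, there is a unique polynomial $p_\alpha$ with coefficients in $\Omega^{\log}_{A\sqcup A'}$ such that, locally uniformly,
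\begin{equation*}
\gamma_\epsilon^*\alpha=p_\alpha(\log\epsilon)+O(\epsilon^{1/2}).
\end{equation*}
The map $\alpha\mapsto p_\alpha(0)$ is a homomorphism of algebras $\Omega^{\log}_{A\circ A'}\to\Omega^{\log}_{A\sqcup A'}$. On smooth forms, it is the pullback under $F_A\times F_{A'}\to F_{A\circ A'}$. It sends $\ell_e$, $d\ell_e$ and $d\log(c_i-c_j)$ to the same forms for the corresponding edge of $A\sqcup A'$. We see on these generators that the maps commute with $d$, are coassociative, are compatible with inclusions of graphs, and preserve $\Omega$ and $\Lambda$.

Consider the symmetric monoidal envelope of our colored operad; its objects are lists of graphs. Evaluating $\Omega$, $\Omega^{\log}$ and $\Lambda$ on the disjoint union of a list, we obtain three contravariant lax symmetric monoidal functors on it, related by the monoidal quasi-isomorphisms of Lemma \ref{llog}. Their values have finite-dimensional cohomology, and their K\"unneth maps are quasi-isomorphisms. Hence their duals are equivalent graph operads in the $\infty$-category of complexes.

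The dual of $\Lambda$ is $\HH_\bullet(F)$. Integration over smooth simplices identifies the dual of $\Omega$ with $C_\bullet(F)$, and it respects the monoidal structures by Fubini's theorem. By Hinich's rectification theorem \cite[Theorem 4.1.1]{Hi15} (see also \cite[Sect.\ 2]{CH20}), two dg algebras over a colored operad in characteristic $0$ that are equivalent in the $\infty$-category of complexes are connected by a chain of quasi-isomorphisms. Together with Lemma \ref{lfm}, this proves the proposition.
\end{proof}

\subsection{Proof of the formality theorem}
Let $n\ge2$ and $m=n+N$. We write $\mathcal{C}_n=\mathcal{C}_2\times\mathcal{C}_{n-2}$, and collect all directions except the first two in the complexes
\begin{equation*}
M_G:=\bigoplus_\sigma P_{G\cap G(\sigma)}[\dim\sigma],
\end{equation*}
where $\sigma$ runs over the nondegenerate simplices of $\mathcal{C}_{n-2}^I$. Like the $P_G$, they have restriction maps and compositions $M_G\otimes M_{G'}\to M_{G\circ G'}$.

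For a dg graph operad $Q$, consider the two-sided bar construction over the poset of graphs on $I$:
\begin{equation*}
\mathcal{B}(Q)(I):=\bigoplus_{p\ge0}\;\bigoplus_{G_0\subsetneq\dots\subsetneq G_p}M_{G_p}\otimes Q_{G_0}[p] .
\end{equation*}
This is the normalization of a simplicial dg operad, so it is a dg operad. As in \eqref{decomp}, it is filtered by the number of edges, and the associated graded complex is
\begin{equation}\label{grbar}
\bigoplus_\Gamma\Op(\bar J_\Gamma)\otimes T^{n-2}_\Gamma\otimes T_\Gamma(Q).
\end{equation}
Here $T_\Gamma(Q)$ is the same bar construction with $M_G$ replaced by $\chi_\Gamma(G)$, which is $\CC$ for $G\supset\Gamma$ and $0$ otherwise. The poset is finite, so a quasi-isomorphism of graph operads induces a quasi-isomorphism on each summand of \eqref{grbar}, and hence on $\mathcal{B}$.

\begin{lemma}\label{ladd}
There is a morphism of filtered dg operads $\mathcal{B}(C_\bullet(\mathcal{U}))\to\Pch_{H,n}(V)$ that induces a quasi-isomorphism on the graded piece of each graph $\Gamma$.
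\end{lemma}
\begin{proof}
Let $\sigma'$ be a simplex of $\mathcal{U}_G$, and $\sigma$ be a simplex of $\mathcal{C}^I_{n-2}$. The graph of every simplex in the shuffle product $\sigma'\times\sigma$ is contained in $G\cap G(\sigma)$. Hence the shuffle product and the restriction maps define a map on the terms with $p=0$, which we extend by zero for $p>0$. It is a morphism of dg operads, because the shuffle map is associative and symmetric.

On the graded pieces, it is induced by the composite
\begin{equation*}
T_\Gamma(C_\bullet(\mathcal{U}))\otimes T_\Gamma^{n-2}\to T_\Gamma^2\otimes T_\Gamma^{n-2}\to T^n_\Gamma .
\end{equation*}
A simplex $\sigma'$ lies in $\mathcal{U}_G$ if and only if $G(\sigma')\subset G$. So, in each degree, the functor $G\mapsto C_\bullet(\mathcal{U}_G)$ is a direct sum of representable functors, one for each $\sigma'$. The bar construction of such a summand is a resolution of $\chi_\Gamma(G(\sigma'))$. Hence the first arrow is a quasi-isomorphism. Two product cubes are disjoint exactly when they are disjoint in one of the two factors. Hence the second arrow is a quasi-isomorphism, by the K\"unneth theorem for pairs.
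\end{proof}

We define the \emph{weight} on $\mathcal{B}(\HH_\bullet(\mathcal{U}))$ by letting the terms with a factor $\HH_k(\mathcal{U}_{G_0})$ have weight $k$. The weight is preserved by the differentials, and is additive under composition.

\begin{lemma}\label{lpure}
The weight $k$ part of $\mathcal{B}(\HH_\bullet(\mathcal{U}))$ has cohomology only in degree $-k(m-1)$.
\end{lemma}
\begin{proof}
By Proposition \ref{pplane} and Lemma \ref{ladd}, the spectral sequence of $\mathcal{B}(\HH_\bullet(\mathcal{U}))$ is isomorphic, starting from $E_1$, to that of Sect.\ \ref{scoh}, compatibly with the decomposition of $E_1$ by graphs. By Lemma \ref{le2}, only forests contribute to $E_2$, and a forest $\Gamma$ with $k$ edges contributes in degree $-k(m-1)$. So it suffices to show that the homology of $T_\Gamma(\HH_\bullet(\mathcal{U}))$ has weight $k$. This complex is quasi-isomorphic to $T^2_\Gamma$, so its homology lies in homological degree $2k$.

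For $\Gamma'\subset\Gamma$, consider the representable contravariant functor that equals $\CC$ on the graphs disjoint from $\Gamma'$ and $0$ on the others. Placed in homological degrees $|\Gamma'|$, these functors form a Koszul resolution of $\chi_\Gamma$. Indeed, its value on $G$ is the augmented chain complex of the simplex with vertex set $\Gamma\setminus G$. Hence $T_\Gamma(\HH_\bullet(\mathcal{U}))$ is quasi-isomorphic, compatibly with weights, to a complex of the form
\begin{equation*}
\bigoplus_{\Gamma'\subset\Gamma}\HH_\bullet(\Conf_{\Gamma'})\bigl[|\Gamma'|\bigr].
\end{equation*}
Since $\Gamma'$ is a forest, $\Conf_{\Gamma'}$ is homotopy equivalent to a torus of dimension $|\Gamma'|$. So an element of weight $j$ has homological degree $j+|\Gamma'|$, where $j\le|\Gamma'|\le k$. This equals $2k$ only for $j=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tformal}]
Let $\mathcal{Z}\subset\mathcal{B}(\HH_\bullet(\mathcal{U}))$ consist, in each weight $k$, of all elements of degree less than $-k(m-1)$ and the cocycles of degree $-k(m-1)$. This bound is linear in $k$, so $\mathcal{Z}$ is a dg suboperad. It is also stable under the differential of $V$. Sending the cocycles of top degree to their classes, and the elements of lower degree to zero, defines a morphism from $\mathcal{Z}$ to the cohomology operad. The latter is $\Pcl_{H,m}(V)$ by Theorem \ref{tcoh}. Due to Lemma \ref{lpure}, both this morphism and the inclusion of $\mathcal{Z}$ are quasi-isomorphisms. We obtain the chain
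\begin{equation*}
\Pch_{H,n}(V)\leftarrow\mathcal{B}(C_\bullet(\mathcal{U}))\simeq\mathcal{B}(\HH_\bullet(\mathcal{U}))\leftarrow\mathcal{Z}\to\Pcl_{H,m}(V). \qedhere
\end{equation*}
\end{proof}

\begin{remark}
Unimodularity was used only in Lemma \ref{lop}(b), in order to identify the cohomology. The proof shows that, for an arbitrary finite-dimensional $\dd$ and $n\ge2$, the operad $\Pch_{H,n}(V)$ is quasi-isomorphic to its cohomology.
\end{remark}

\section{Vertex $H$-Pseudoalgebras}\label{sec5}

In this section, we translate Theorem \ref{tformal} into a statement about algebras, and examine the hypothesis $n\ge2$. As before, $m=n+N\ge1$.

\subsection{Quantization of Poisson pseudoalgebras}
For a dg operad $\mathcal{P}$, let
\begin{equation*}
\widehat W(\mathcal{P}):=\prod_{r\ge1}\mathcal{P}(r)^{S_r}
\end{equation*}
be the completion of its universal Lie superalgebra (see \cite{Ta02} and \cite[Sect.\ 2.3]{BW23}), taken with the total grading and the total differential $d$. The factors with $r\ge2$ form a pronilpotent subalgebra $\widehat W_+(\mathcal{P})$. A \emph{Maurer--Cartan element} is an element $X=X_2+X_3+\cdots$ of $\widehat W_+(\mathcal{P})$ of degree $1$ such that $dX+\frac12[X,X]=0$. Its \emph{cohomology complex} is $(\widehat W(\mathcal{P}),d+\mathrm{ad}_X)$. Maurer--Cartan elements are considered up to the gauge action of the degree $0$ part of $\widehat W_+(\mathcal{P})$.

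\begin{definition}
An \emph{$n$-vertex $H$-pseudoalgebra} structure on $V$ is a Maurer--Cartan element for the operad $\Pch_{H,n}(V[m])$. A \emph{homotopy Poisson $H$-pseudoalgebra} structure of degree $1-m$ on $V$ is a Maurer--Cartan element for $\Pcl_{H,m}(V[m])$.
\end{definition}

By Example \ref{exs}, the first notion is a homotopy version of a non-unital vertex algebra for $(n,N)=(0,1)$. For $N=0$, it is a non-unital $E_n$-algebra, due to the Koszul self-duality of little cubes \cite{Fr11}.

The second notion makes sense for any graded $H$-module $A$, projective or not. When $X=X_2$, we call it a \emph{Poisson pseudoalgebra of degree} $1-m$. As in \cite[Sect.\ 4.3]{BW23}, the graph with one edge then gives a commutative associative product of degree $0$, and the graph with no edges gives a pseudobracket of degree $1-m$ satisfying the Jacobi identity and the Leibniz rule.

Suppose that $m\ge2$ and that $V$ has zero differential. By Theorem \ref{tcoh}, for every $n$-vertex pseudoalgebra structure $X$ on $V$, the cohomology class of $X_2$ is a Poisson pseudoalgebra structure of degree $1-m$. We call it the \emph{classical limit} of $X$.

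\begin{theorem}\label{tquant}
Let $n\ge2$.

{\rm(a)} There is a bijection between the gauge classes of $n$-vertex pseudoalgebra structures on $V$ and those of homotopy Poisson pseudoalgebra structures of degree $1-m$ on $V$. Corresponding structures have quasi-isomorphic cohomology complexes.

{\rm(b)} Every Poisson pseudoalgebra of degree $1-m$ that is projective over $H$ is the classical limit of an $n$-vertex pseudoalgebra with the same cohomology.

{\rm(c)} Let $A$ be an arbitrary Poisson pseudoalgebra of degree $1-m$, and $V\to A$ be a projective resolution of finite length. Then the structure of $A$ lifts to a homotopy Poisson pseudoalgebra structure on $V$, and hence gives an $n$-vertex pseudoalgebra structure on $V$.
\end{theorem}
\begin{proof}
(a) The chain of Theorem \ref{tformal} induces morphisms of complete dg Lie algebras that are quasi-isomorphisms in each arity. By the Goldman--Millson theorem \cite{DR15}, such a morphism gives a bijection on gauge classes of Maurer--Cartan elements. It remains a quasi-isomorphism after twisting by $X$, since $\mathrm{ad}_X$ raises the arity.

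(b) The bijection of (a) preserves the cohomology class of $X_2$.

(c) Resolutions of finite length exist, because $H$ has global dimension $N$. Abbreviate $\mathcal{P}(V)=\Pcl_{H,m}(V[m])$, and let $\mathcal{P}(V;A)$ be the analogous space of operations with inputs in $V[m]$ and output in $A[m]$. The functor $W\mapsto W_\pi$ is exact, and $V^{\otimes I}$ is a bounded complex of graded projective $H^\pi$-modules. Hence $\mathcal{P}(V)\to\mathcal{P}(V;A)$ is a surjective total quasi-isomorphism. The same is then true for the morphism of operads
\begin{equation*}
\mathcal{P}(V)\times_{\mathcal{P}(V;A)}\mathcal{P}(A)\to\mathcal{P}(A).
\end{equation*}
As its kernel is acyclic, we can lift the Maurer--Cartan element of $A$ one arity at a time, and then project it to $\mathcal{P}(V)$.
\end{proof}

The cohomology in (b) is the classical cohomology of \cite[Sect.\ 4.5]{BW23}, completed and without the term of arity zero.

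\begin{example}
Let $A$ be a purely even Poisson pseudoalgebra in the sense of \cite{BW23}. For instance, it can be the symmetric algebra of a Lie pseudoalgebra, an affine Poisson pseudoalgebra, or, for $N=1$, a classical $W$-algebra. Choose $n\ge2$ so that $m$ is odd, and let $\hbar$ be a variable of degree $1-m$. Then $A[\hbar]$, with the pseudobracket $\hbar[a*b]$, is a Poisson pseudoalgebra of degree $1-m$, to which Theorem \ref{tquant}(c) applies.
\end{example}

\subsection{Quasiconstants and the cases $n=0,1$}
Let $K$ be a unital commutative $H$-differential algebra, whose elements we call \emph{quasiconstants}. For example, if $\dd$ is abelian and $K$ is the ring of functions on an affine variety that is \'etale over $\CC^N$, then $K\,\#\,H$ is its ring of differential operators. This is the setting of \cite{BD04}, in which translation invariance is not assumed.

Suppose that $V$ is a bounded complex of graded projective $K\,\#\,H$-modules. The algebra $K^{\otimes I}$ acts on $V^{\otimes I}$. It also acts on $V_I$ by
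\begin{equation*}
a\cdot(g\otimes_Hv)=g_{(1)}\otimes_H\mathrm{mult}(g_{(-2)}a)\,v,
\end{equation*}
where $\mathrm{mult}\colon K^{\otimes I}\to K$ is the product. This action commutes with $R_I$. Let $\Op^K(M)\subset\Op(M)$ consist of the $K^{\otimes I}$-linear maps. Formulas \eqref{clcomp} and \eqref{chcomp} preserve this linearity, so we obtain operads $\mathcal{P}^{ch,K}_{H,n}(V)$ and $\mathcal{P}^{cl,K}_{H,m}(V)$.

\begin{theorem}\label{tsharp}
Fix $H$ and $n$ with $m\ge1$. The operads $\mathcal{P}^{ch,K}_{H,n}(V)$ and $\mathcal{P}^{cl,K}_{H,m}(V)$ are connected by total quasi-isomorphisms for all $K$ and $V$ if and only if $n\ge2$.
\end{theorem}
\begin{proof}
The proof of Lemma \ref{lop}(a) applies to $\Op^K$, with $(K\,\#\,H)\otimes U$ in place of $H\otimes U$. The isomorphism of Lemma \ref{lop}(b) matches the $K^{\otimes I}$-linear maps on the two sides, because $\delta_\Gamma\otimes V^{\otimes I}$ is stable under $K^{\otimes I}$ and generates $L_\pi\otimes V^{\otimes I}$. No other property of $\Op$ was used in Sects.\ \ref{sec3} and \ref{sec4}. This proves the ``if'' part.

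Now let $n\le1$. Take $K=H^*$, which is a ring of power series in $N$ variables, and let $Z$ be the Koszul resolution of its residue field. Then $V=(K\,\#\,H)\otimes_KZ$ is a free resolution of the module $H$ of distributions supported at the origin. We have
\begin{equation*}
\Op^K(M)=\Hom_{R_I}\bigl(M,\Hom_{K^{\otimes I}}(Z^{\otimes I},V_I)\bigr).
\end{equation*}
The inner term is a bounded complex of injective $R_I$-modules. It is quasi-isomorphic to $\Hom_{K^{\otimes I}}(Z^{\otimes I},H^I)$, whose cohomology is $\CC\cdot1$. Hence the total complex of $\Op^K(M)$ computes $\mathrm{RHom}_{R_I}(M,\CC)$.

For $M=J_G$ with $G\ne\emptyset$, this complex is acyclic, since the derived fiber of $J_e$ at the origin vanishes. For $G=\emptyset$, its cohomology is spanned by the class that induces the identity map $H^{\otimes I}\to H^I\otimes_HH$. These classes are symmetric and closed under composition. Therefore the simplices with $G(\sigma)=\emptyset$ span a totally quasi-isomorphic suboperad of $\mathcal{P}^{ch,K}_{H,n}(V)$, and its total cohomology is the homology of the operad of disjoint little $n$-cubes. For $n=0$, this vanishes in arity $2$. For $n=1$, it is the associative operad.

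On the other hand, $\mathcal{P}^{cl,K}_{H,m}(V)$ is graded by the number of edges. In arity $2$, its two graded pieces are $\Op^K(R_I)$ and a shift of $\Op^K(L_{\{I\}})$. Each has one-dimensional total cohomology, because $L_{\{I\}}[-N]$ and $R_I$ have the same derived fiber at the origin. This settles the case $n=0$.

For $n=1$, a total quasi-isomorphism would give a grading of the associative operad in which the two $S_2$-stable lines of arity $2$ have different degrees. These lines are spanned by $a\bullet b=ab+ba$ and $[a,b]=ab-ba$. Such a grading does not exist, because
\begin{equation*}
(a\bullet b)\bullet c-a\bullet(b\bullet c)=[b,[a,c]]\ne0 . \qedhere
\end{equation*}
\end{proof}

\begin{remark}
The above counterexample uses quasiconstants. We do not decide here whether $\Pch_{H,n}(V)$ can fail to be formal for $K=\CC$, $n\le1$ and $m\ge2$.
\end{remark}

\end{document}
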